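# The sharp $A_2$ theorem for rough singular integrals with values in Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the dyadic domination theorem and the $A_2$ theorem of Hänninen and Hytönen to Banach space valued singular integrals whose kernels have no pointwise regularity. We prove the bound $[w]_{A_2}^{3/2}$ for this class and show that it is sharp. The class includes the rough homogeneous singular integrals $T_\Omega$, $\Omega\in L^\infty$, with values in any UMD space. Already for scalar functions, this improves the known bound $[w]_{A_2}^2$ and disproves the linear bound conjectured by Hytönen, Roncal and Tapiola.

## 1. Introduction

Throughout, $E$ is a complex Banach space with norm $|\cdot|$, $1<p<\infty$, and $\sigma=w^{1-p'}$. We write $\langle f\rangle_Q$ for the average over a cube, $M$ for the Hardy–Littlewood maximal operator, and
$$[w]_{A_p}=\sup_Q\langle w\rangle_Q\langle\sigma\rangle_Q^{p-1},\qquad [w]_{A_\infty}=\sup_Q\frac1{w(Q)}\int_QM(w1_Q).$$

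### 1.1. Previous results

Hänninen and Hytönen [HH] dominated every $E$-valued Calderón–Zygmund operator with a Hölder continuous kernel by a series of positive dyadic shifts. They deduced the bound $[w]_{A_p}^{\max(1,1/(p-1))}$ on $L^p(w;E)$, whose exponent is optimal. Hölder continuity was later relaxed to Dini continuity [La, HRT, Le1]. Lorist [Lo] proved the $E$-valued theorem for Dini kernels on spaces of homogeneous type.

The model operator without pointwise regularity is
$$T_\Omega f=\mathrm{p.v.}\,\frac{\Omega(z/|z|)}{|z|^d}*f,\qquad \Omega\in L^\infty(S^{d-1}),\quad \int\Omega=0,\quad d\ge2 .$$
Hytönen, Roncal and Tapiola [HRT] proved $\|T_\Omega\|_{L^2(w)}\lesssim[w]_{A_2}^2$ and conjectured a linear bound. Lerner [Le2] showed that the quadratic bound is sharp for $M\circ T_\Omega$. The best estimate for $T_\Omega$ in terms of $[w]_{A_p}$ known to us is
$$\|T_\Omega\|_{L^p(w)}\lesssim\|\Omega\|_\infty[w]_{A_p}^{p'}.\tag{1.1}$$
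It is due to Li, Pérez, Rivera-Ríos and Roncal [LPRR] and rests on the sparse bound of [CCDO], which was recently extended to maximal truncations in [W].

Sparse bounds transfer to UMD function spaces [LoN]. For general UMD spaces, Hytönen [Hy2] pointed out an obstacle: Seeger's weak type $(1,1)$ theorem [S] had no Banach space valued extension.

### 1.2. New results

Let $\mathcal D_j$ be the set of dyadic cubes of side $2^j$, and let $\mathcal D=\bigcup_j\mathcal D_j$. For $Q\in\mathcal D_j$ we call $j(Q)=j$ its *scale*. The *neighbours* of $Q$ are the $3^d$ cubes of $\mathcal D_j$ that make up $3Q$. Ancestors of neighbours, taken at a common scale, are again neighbours.

**Definition.** Let $T=\sum_jT_j$ be a finite sum of operators $T_jf(y)=\int K_j(y,x)f(x)\,dx$ with Bochner measurable kernels $K_j:\mathbb R^d\times\mathbb R^d\to\mathcal L(E)$. We call $T$ *$\delta$-admissible*, where $\delta>0$, if the following hold.

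- **(H1)** $\|K_j(y,x)\|\le2^{-jd}1_{\{|x-y|\le2^j\}}$.
- **(H2)** $\|\sum_{j\le j(R)}T_j(f1_R)\|_1\le|R|\,\|f\|_\infty$ for all $R\in\mathcal D$.
- **(H3)** Let $R\in\mathcal D$ and $s\ge1$. Let $P$ range over finitely many disjoint dyadic subcubes of $R$ with $j(P)+s\le j(R)$. If $b_P$ is supported in $P$, $\int b_P=0$ and $\|b_P\|_1\le|P|$, then
$$\Big\|\sum_PT_{j(P)+s}b_P\Big\|_1\le2^{-\delta s}|R|.$$
The same holds for the adjoints $T_j^*$, acting on $E^*$-valued functions.

No constant below depends on the number of terms $T_j$.

Up to a constant factor, the smooth truncations of the operators in [HH] are admissible. Conditions (H1) and (H3) are immediate for them, and (H2) follows from the usual uniform boundedness of truncations.

We now define the dominating forms. A family $\mathcal S\subset\mathcal D$ is *Carleson* if $\sum_{P\in\mathcal S,P\subseteq R}|P|\le C_d|R|$ for all $R\in\mathcal D$. For such a family put
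$$h_j^k(x)=\#\{P\in\mathcal S:\ x\in P,\ j-k\le j(P)<j\}.$$
Let $D=2^{d+2}$, and fix a power of two $\kappa\ge2$ such that
$$D^{2/\kappa}\le2^{\delta/8}.\tag{1.2}$$
For $L\in\mathbb L=\{4^i\kappa^2:i\ge1\}$ write
$$m=\sqrt L,\qquad \tau_j(y)=\inf\{k\ge1:h_j^k(y)\ge m\}.$$
Note that $m\le L/\kappa$. Let $\Gamma_j^L$ be the set of pairs $(x,y)$ that lie in neighbouring cubes of $\mathcal D_j$ and satisfy
$$h_j^L(x)\ge1,\qquad h_j^L(y)\ge L/\kappa,\qquad \tau_j(y)\le\kappa\max\{m,h_j^L(x)\}.$$
The second condition forces $\tau_j(y)\le L$, so $\Gamma_j^L$ is a union of products of cubes of $\mathcal D_{j-L}$. Thus
$$\mathcal B_L(f,g)=\sum_j2^{-jd}\iint_{\Gamma_j^L}f(x)g(y)\,dx\,dy$$
is a positive dyadic form of complexity $L$.

**Theorem 1 (domination).** *Let $T$ be $\delta$-admissible. Let $f$ and $g$ be compactly supported dyadic step functions with values in $E$ and $E^*$. There is a finite Carleson family $\mathcal S$ such that*
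$$|\langle Tf,g\rangle|\lesssim_{d,\delta}\sum_{S\in\mathcal S}\langle|f|\rangle_{3S}\langle|g|\rangle_{3S}|S|+\sum_{L\in\mathbb L}\big(\mathcal B_L(|f|,|g|)+\mathcal B_L(|g|,|f|)\big).$$

**Theorem 2 (weighted bounds).** *Let $E$ be any Banach space and let $T$ be $\delta$-admissible. Then*
$$\|T\|_{L^2(w;E)}\lesssim_{d,\delta}[w]_{A_2}^{1/2}\big([w]_{A_\infty}+[w^{-1}]_{A_\infty}\big)\lesssim[w]_{A_2}^{3/2},$$
*and, for $1<p<\infty$,*
$$\|T\|_{L^p(w;E)}\lesssim_{d,\delta,p}[w]_{A_p}^{\frac1p+\max(1,\frac1{p-1})}.$$

**Theorem 3 (rough kernels).** *Let $E$ be a UMD space. Then $T_\Omega$ satisfies the estimates of Theorem 2 with constant $C_{d,p,E}\|\Omega\|_\infty$. Moreover, $T_\Omega$ is bounded from $L^1(\mathbb R^d;E)$ to $L^{1,\infty}(\mathbb R^d;E)$.*

**Theorem 4 (sharpness).** *For each $d\ge2$ there is an even $\Omega$ with mean zero and $\|\Omega\|_\infty=1$ that has the following property. For every $1<p<\infty$ and every sufficiently large $t$, some weight satisfies*
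$$[w]_{A_p}\le t,\qquad \|T_\Omega\|_{L^p(w)}\ge c_{d,p}\,t^{1+\frac1{p(p-1)}}.$$

Thus **the sharp $A_2$ exponent is exactly $3/2$**, with no logarithmic correction. The forms $\mathcal B_L$ cannot be omitted from Theorem 1, since the first sum alone obeys the linear bound.

For every $p$, Theorem 3 strictly improves (1.1), and Theorem 4 shows that the Calderón–Zygmund exponent fails. For $p\ne2$ our upper and lower exponents differ, and we do not determine the sharp one. Also, Theorem 1 is a domination of bilinear forms, whereas the domination in [HH] is pointwise.

## 2. Carleson families

If $\mathcal V\subset\mathcal D$, then $\pi_{\mathcal V}Q$ denotes the smallest member of $\mathcal V$ containing $Q$. The next two lemmas are standard.

**Lemma 2.1.** *Let $\mathcal A$ be a finite Carleson family and let $u_1,u_2\ge0$ be locally integrable. There is a Carleson family $\mathcal V\supset\mathcal A$, consisting of subcubes of members of $\mathcal A$, such that*
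$$\langle u_i\rangle_Q\le4\langle u_i\rangle_{\pi_{\mathcal V}Q}\qquad(i=1,2)$$
*whenever $Q\in\mathcal D$ lies in a member of $\mathcal A$. If the $u_i$ are dyadic step functions, then $\mathcal V$ is finite.*

*Proof.* Start with the maximal cubes of $\mathcal A$. Having selected $V$, select the maximal dyadic $Q\subsetneq V$ such that either $Q\in\mathcal A$ or $\langle u_i\rangle_Q>4\langle u_i\rangle_V$ for some $i$. The cubes of the second kind have total measure at most $|V|/2$.

Let $\Sigma$ be the total measure of the selected cubes in $R$ with scale at least $-k$. Then $\Sigma\le|R|+C_d|R|+\Sigma/2$, and letting $k\to\infty$ gives the Carleson condition. The other assertions follow from the construction. ∎

For a Carleson family $\mathcal S$, put $\nu_R(y)=\#\{P\in\mathcal S:y\in P\subseteq R\}$.

**Lemma 2.2.** *For $R\in\mathcal D$, $n\ge1$, $\lambda\ge1$ and $0<\gamma\le1$,*
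$$\int\nu_R\,dw\lesssim[w]_{A_\infty}w(R),\tag{2.1}$$
$$w\{\nu_R\ge n\}\lesssim e^{-cn/[w]_{A_\infty}}w(R),\tag{2.2}$$
$$\sum_{P\in\mathcal S,\,P\subseteq R}\langle w\rangle_{\lambda P}^{1-\gamma}|P|\lesssim_{\lambda,\gamma}\langle w\rangle_{\lambda R}^{1-\gamma}|R|.\tag{2.3}$$

*Proof.* The cubes of a Carleson family have pairwise disjoint subsets of comparable measure [LN]. Hence the left side of (2.1) is $\lesssim\int_RM(w1_R)$, which proves (2.1). Similarly, the left side of (2.3) is $\lesssim\int_RM(w1_{\lambda R})^{1-\gamma}$, and Kolmogorov's inequality applies.

By (2.1) there is an integer $k\approx[w]_{A_\infty}$ such that $w\{\nu_P>k\}\le w(P)/2$ for all $P\in\mathcal D$. The set $\{\nu_R>ik\}$ is a disjoint union of cubes $P\in\mathcal S$ on which $\nu_R=ik+\nu_P$. Therefore $w\{\nu_R>(i+1)k\}\le\frac12w\{\nu_R>ik\}$, which gives (2.2). ∎

## 3. Proof of Theorem 1

Steps 1 and 2 adapt the stopping-time scheme of [CCDO]. The main new point is the treatment of the interaction of the two bad parts in Steps 3 and 4.

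Choose $j_0<j_1$ so that $f$ and $g$ are constant on the cubes of $\mathcal D_{j_0}$, and $T_j=0$ unless $j_0<j\le j_1$.

### Step 1. The family $\mathcal S$

Select the cubes of $\mathcal D_{j_1}$ that meet the support of $f$. Having selected $S$, select its *successors*. These are the maximal dyadic $S'\subsetneq S$ with $j(S')>j_0$ such that
$$\langle|f|\rangle_{3S'}>C_0\langle|f|\rangle_{3S}\quad\text{or}\quad\langle|g|\rangle_{3S'}>C_0\langle|g|\rangle_{3S}.$$
For large $C_0=C_0(d)$, the maximal theorem gives $\sum|S'|\le|S|/2$. So the selected cubes form a Carleson family $\mathcal S_0$.

Let $\mathcal C(S)$ consist of the dyadic $Q\subseteq S$ with $j(Q)>j_0$ that lie in no successor of $S$. These families are pairwise disjoint, and
$$\langle Tf,g\rangle=\sum_{S\in\mathcal S_0}\Lambda_S(f,g),\qquad\Lambda_S(f,g)=\sum_{Q\in\mathcal C(S)}\langle T_{j(Q)}(f1_Q),g\rangle .$$

Let $\mathcal C^*(S)$ be the set of neighbours of cubes in $\mathcal C(S)$. It is closed under taking ancestors up to scale $j(S)$. Let $\mathcal P(S)$ consist of the dyadic children of cubes in $\mathcal C^*(S)$ that are not themselves in $\mathcal C^*(S)$. Then:

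- $\mathcal P(S)$ is a partition of $3S$;
- every cube in $\mathcal C^*(S)$ is a union of strictly smaller cubes of $\mathcal P(S)$;
- $\langle|f|\rangle_P\lesssim\langle|f|\rangle_{3S}$ and $\langle|g|\rangle_P\lesssim\langle|g|\rangle_{3S}$ for $P\in\mathcal P(S)$.

The family $\bigcup_S\mathcal P(S)$ is Carleson. To see this, suppose that $P\in\mathcal P(S)$ and $P\subsetneq R$.

- If $j(S)\le j(R)$, then $S\subset3R$. These $P$ have total measure at most $\sum_{S\subset3R}|3S|\lesssim|R|$.
- If $j(S)>j(R)$, then $R\in\mathcal C^*(S)$. This holds for at most $3^d$ cubes $S$, and each contributes at most $|R|$.

Let $\mathcal S$ be the family given by Lemma 2.1 for $\mathcal A=\mathcal S_0\cup\bigcup_S\mathcal P(S)$, $u_1=|f|$ and $u_2=|g|$.

### Step 2. Terms containing a good part

Fix $S\in\mathcal S_0$, and write $\mathcal C,\mathcal P,\Lambda$ for the associated objects. We may restrict $f,g$ to $3S$ and normalize $\langle|f|\rangle_{3S}=\langle|g|\rangle_{3S}=1$. Put
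$$f_0=\sum_{P\in\mathcal P}\langle f\rangle_P1_P,\qquad\Delta_Pf=(f-\langle f\rangle_P)1_P,$$
and likewise for $g$. Then $\|f_0\|_\infty+\|g_0\|_\infty\lesssim1$.

A sum over $Q\in\mathcal C$ equals the sum over all $Q\subseteq S$, minus the sums over $Q\subseteq S'$ for the successors $S'$. Hence (H2) gives $|\Lambda(f_0,g_0)|\lesssim|S|$.

Let $P^{(s)}$ denote the $s$-th dyadic ancestor of $P$. By (H3),
$$|\Lambda(f-f_0,g_0)|\lesssim\sum_{s\ge1}\Big\|\sum_{P\in\mathcal P,\ P^{(s)}\in\mathcal C}T_{j(P)+s}\Delta_Pf\Big\|_1\lesssim|S|.$$

Next, let $c_i=\sum_{P\in\mathcal P\cap\mathcal D_i}\Delta_Pg$. Then
$$\Lambda(f_0,g-g_0)=\sum_{s\ge1}\Big(I_s(S)-\sum_{S'}I_s(S')\Big),\qquad I_s(R)=\Big\langle f_01_R,\sum_{j\le j(R)}T_j^*c_{j-s}\Big\rangle .$$
Only cubes $P\subset3R$ contribute to $I_s(R)$. Applying (H3) in each neighbour of $R$ gives $|I_s(R)|\lesssim2^{-\delta s}|R|$. Thus $|\Lambda(f_0,g-g_0)|\lesssim|S|$.

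### Step 3. Expanding the bad parts

Let $\mathcal T$ be the set of cubes of $\mathcal S$ contained in a member of $\mathcal P$, regarded as a forest under inclusion. The *generation* $n(P)\ge1$ of $P\in\mathcal T$ is the number of members of $\mathcal T$ containing $P$. Define
$$f_P=\Delta_Pf-\sum_{P_1\text{ a child of }P\text{ in }\mathcal T}\Delta_{P_1}f .$$
By Lemma 2.1, $\langle|f|\rangle_{P_1}\le D\langle|f|\rangle_P$ for each child, and $|f|\le4\langle|f|\rangle_P$ on the rest of $P$. Hence
$$f-f_0=\sum_{P\in\mathcal T}f_P,\qquad\int f_P=0,\qquad\langle|f|\rangle_P+\|f_P\|_\infty\lesssim D^{n(P)}.\tag{3.1}$$

Call $\mathcal U\subset\mathcal T$ *convex* if it contains every member of $\mathcal T$ lying between two of its members. For convex $\mathcal U$ the sum $\sum_{\mathcal U}f_P$ telescopes. It equals the sum of $\Delta_Pf$ over the maximal cubes of $\mathcal U$, minus the same sum over the children of members of $\mathcal U$ that are outside $\mathcal U$. Each of these two families is disjoint, so
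$$\Big\|\sum_{P\in\mathcal U}f_P\Big\|_1\le4\int_{\bigcup\mathcal U}|f|.\tag{3.2}$$
The same statements hold for $g$.

It remains to estimate
$$\Lambda(f-f_0,g-g_0)=\sum_{(Q,P,P')}\langle T_{j(Q)}f_P,g_{P'}\rangle,\tag{3.3}$$
where $Q\in\mathcal C$, $P,P'\in\mathcal T$, $P\subset Q$ and $P'\subset3Q$. Attach to each triple the parameters
$$n=n(P),\quad n'=n(P'),\quad s=j(Q)-j(P),\quad s'=j(Q)-j(P').$$
All members of $\mathcal T$ containing $P$ or $P'$ have scale less than $j(Q)$. Therefore $n\le s$, $n'\le s'$, and
$$h_{j(Q)}^{s}\ge n\ \text{ on }P,\qquad h_{j(Q)}^{s'}\ge n'\ \text{ on }P'.\tag{3.4}$$

We need one consequence of (H3). Fix $s,s'\ge1$, and let $P$ and $P'$ each range over a disjoint subfamily of $\mathcal T$. Let $b_P$ and $c_{P'}$ be supported in $P$ and $P'$. Let $\Sigma$ be the sum of $\langle T_{j(Q)}b_P,c_{P'}\rangle$ over the triples with these values of $s,s'$. Then
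$$\begin{aligned}|\Sigma|&\lesssim2^{-\delta s}|S|\,\sup\langle|b_P|\rangle_P\,\sup\|c_{P'}\|_\infty&&\text{if all }\textstyle\int b_P=0,\\|\Sigma|&\lesssim2^{-\delta s'}|S|\,\sup\|b_P\|_\infty\,\sup\langle|c_{P'}|\rangle_{P'}&&\text{if all }\textstyle\int c_{P'}=0.\end{aligned}\tag{3.5}$$
Indeed, discard the $P$ with $P^{(s)}\notin\mathcal C$ and the $P'$ with $j(P')+s'>j(S)$. For independent random signs $\varepsilon_j$,
$$\Sigma=\mathbb E\Big\langle\sum_P\varepsilon_{j(P)+s}T_{j(P)+s}b_P,\ \sum_{P'}\varepsilon_{j(P')+s'}c_{P'}\Big\rangle .$$
The $c_{P'}$ have disjoint supports, so (H3) gives the first bound. For the second, move $T_j$ to the other side before inserting the signs, and apply (H3) in the neighbours of $S$.

### Step 4. Sorting the triples

By (3.1) and (3.5), the triples with $\max(s,s')\le\kappa^2$ contribute $O(|S|)$. Every other triple satisfies
$$L/4<\max(s,s')\le L$$
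for exactly one $L\in\mathbb L$. Fix this $L$, and recall that $m=\sqrt L\le L/\kappa$.

**Case (a): $n,n'<L/\kappa$.** For fixed $n,n',s,s'$, estimates (3.1), (3.5) and (1.2) give the bound
$$C2^{-\delta L/4}D^{2L/\kappa}|S|\le C2^{-\delta L/8}|S|.$$
There are at most $L^4$ choices of the parameters. The total over all $L$ is $O(|S|)$.

**Case (b): $n'\ge L/\kappa$.** Let $\widehat P\in\mathcal T$ be the ancestor of $P'$ of generation $m$, and put $t=j(Q)-j(\widehat P)$.

First consider the triples with $t>\kappa\max(m,n)$. Fix $n,n',s,s',t$. For each cube $\widehat P$ of generation $m$, let $c_{\widehat P}$ be the sum of $g_{P'}$ over
$$P'\subseteq\widehat P,\qquad n(P')=n',\qquad j(P')=j(\widehat P)+t-s'.$$
These $P'$ are disjoint. So $c_{\widehat P}$ has mean zero and, by (3.1) and (3.2), $\|c_{\widehat P}\|_1\lesssim D^m|\widehat P|$. The second estimate in (3.5), with $t$ in place of $s'$, bounds the contribution by
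$$C2^{-\delta t}D^{n+m}|S|\le C2^{-\delta t/2}|S|\le C2^{-\delta\sqrt L}|S|.$$
There are at most $L^5$ choices of the parameters. Again the total over all $L$ is $O(|S|)$.

Now consider the triples with $t\le\kappa\max(m,n)$. Fix $Q\in\mathcal C\cap\mathcal D_j$ and $\widehat P\subset3Q$, which fixes $t$. The families
$$\mathcal U_k=\{P\subset Q:\ s\le k,\ t\le\kappa\max(m,n)\},\qquad\mathcal U_k'=\{P'\subseteq\widehat P:\ s'\le k,\ n'\ge L/\kappa\}$$
are convex. The pairs $(P,P')$ under consideration form the set $(\mathcal U_L\times\mathcal U_L')\setminus(\mathcal U_{L/4}\times\mathcal U'_{L/4})$. By (H1) and (3.2), their contribution is at most
$$32\cdot2^{-jd}\int_{\bigcup\mathcal U_L}|f|\int_{\bigcup\mathcal U'_L}|g|.$$
If $x\in\bigcup\mathcal U_L$ and $y\in\bigcup\mathcal U_L'$, then (3.4) gives
$$h_j^L(x)\ge1,\qquad h_j^L(y)\ge L/\kappa,\qquad\tau_j(y)\le t\le\kappa\max\{m,h_j^L(x)\}.$$
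Thus $(x,y)\in\Gamma_j^L\cap(Q\times\widehat P)$. Summing over the disjoint cubes $\widehat P$, we obtain the bound
$$32\cdot2^{-jd}\iint_{\Gamma_j^L}1_Q(x)|f(x)||g(y)|\,dx\,dy.$$
Each $Q$ belongs to at most one family $\mathcal C(S)$. So the sum over $Q$ and $S$ is at most $32\,\mathcal B_L(|f|,|g|)$.

**Case (c): $n'<L/\kappa\le n$.** Repeat case (b) with the roles of $P$ and $P'$ exchanged, using the first estimate in (3.5). The extra restriction $n'<L/\kappa$ preserves convexity. We obtain $O(|S|)$ for each $S$, together with the terms $32\,\mathcal B_L(|g|,|f|)$.

Undoing the normalization and summing over $S$ proves Theorem 1. ∎

**Remark.** For an $\alpha$-Hölder kernel and $P\in\mathcal P$, we have $\|T_{j(P)+s}\Delta_Pf\|_\infty\lesssim2^{-\alpha s}2^{-sd}$. Also $\int_{3Q}|g-g_0|\lesssim|Q|$ for $Q\in\mathcal C$. So (3.3) is $O(|S|)$ directly, and the forms $\mathcal B_L$ are not needed. In that case the argument gives the linear bound of [HH] for the truncated operators.

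## 4. Proof of Theorem 2

Write $A=[w]_{A_p}$, $A_w=[w]_{A_\infty}$ and $A_\sigma=[\sigma]_{A_\infty}$. Constants in this section depend only on $d,p,\kappa$.

**Proposition 4.1.** *For every finite Carleson family $\mathcal S$, every $L\in\mathbb L$ and all $f,g\ge0$,*
$$\mathcal B_L(f,g)\lesssim A^{1/p}e^{-cL/A_w}\Big(L+L^{\max(\frac12,\frac1{p'})}A_\sigma^{1/p}+L^{1/p}A_w^{1/p'}\Big)\|f\|_{L^p(w)}\|g\|_{L^{p'}(\sigma)}.$$

### 4.1. Reduction to testing

We use the method of parallel stopping cubes; see [Hy1]. The point of the lemma is that the complexity $L$ does not multiply the testing constants.

**Lemma 4.2.** *Let $k_j\ge0$ be finitely many kernels. Assume that $k_j$ is constant on products of cubes of $\mathcal D_{j-L}$, and vanishes unless $x,y$ lie in neighbouring cubes of $\mathcal D_j$. Suppose that, for all $j$, all $R\in\mathcal D$ and all $F,G\ge0$,*
$$\iint k_j(x,y)F(x)G(y)\,d\sigma(x)\,dw(y)\le\mathfrak a\|F\|_{L^p(\sigma)}\|G\|_{L^{p'}(w)},$$
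$$\Big\|\sum_{j\le j(R)}\int_Rk_j(x,\cdot)\,d\sigma(x)\Big\|_{L^p(w)}\le\mathfrak T\sigma(R)^{1/p},$$
$$\Big\|\sum_{j\le j(R)}\int_Rk_j(\cdot,y)\,dw(y)\Big\|_{L^{p'}(\sigma)}\le\mathfrak T^*w(R)^{1/p'}.$$
*Then*
$$\sum_j\iint k_jFG\,d\sigma\,dw\lesssim(L\mathfrak a+\mathfrak T+\mathfrak T^*)\|F\|_{L^p(\sigma)}\|G\|_{L^{p'}(w)}.$$

*Proof.* Normalize both norms to be $1$. Write $F_U$ for the $\sigma$-average of $F$ on $U$, and $G_V$ for the $w$-average of $G$ on $V$.

Start with all cubes of a scale exceeding every relevant $j$. Form the principal cubes $\mathcal F$ of $F$ and $\mathcal G$ of $G$, stopping whenever the average more than doubles. The weighted dyadic maximal theorem gives
$$\sum_{U\in\mathcal F}F_U^p\sigma(U)\lesssim1,\qquad\sum_{V\in\mathcal G}G_V^{p'}w(V)\lesssim1 .$$

Given $(j,x,y)$, let $U\in\mathcal F$ and $V\in\mathcal G$ be the smallest principal cubes of scale at least $j-L$ containing $x$ and $y$, respectively. By the constancy assumption, we may replace $F(x)G(y)$ by $4F_UG_V$ in the $j$-th integral. We split into three regions.

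In the first region, $j(U),j(V)\le j+L$. Its contribution is at most
$$4\mathfrak a\sum_j\Big(\sum_{|j(U)-j|\le L}F_U^p\sigma(U)\Big)^{1/p}\Big(\sum_{|j(V)-j|\le L}G_V^{p'}w(V)\Big)^{1/p'}\lesssim L\mathfrak a .$$

In the second region, $j(U)>j+L$ and $j(U)\ge j(V)$. Put $i=j(V)$ if $j(V)\ge j$, and $i=j(V)+L$ otherwise. Then $j\le i\le j(U)$. The cube $R\in\mathcal D_i$ containing $x$ is therefore a neighbour of $V$ or of $V^{(L)}$, and $U=\pi_{\mathcal F}R$. So $U$ belongs to a set $\mathcal N(V)$ of at most $2\cdot3^d$ cubes that depends only on $V$. The contribution of this region is at most
$$4\sum_UF_U\int\Big(\sum_{j\le j(U)}\int_Uk_j\,d\sigma\Big)\sup_{V:\,U\in\mathcal N(V)}G_V1_V\,dw.$$
By the testing condition and Hölder's inequality, this is at most
$$4\mathfrak T\sum_UF_U\sigma(U)^{1/p}\Big(\sum_{V:\,U\in\mathcal N(V)}G_V^{p'}w(V)\Big)^{1/p'}\lesssim\mathfrak T .$$

The remaining region is symmetric to the second and contributes $O(\mathfrak T^*)$. ∎

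### 4.2. Auxiliary estimates

Put $Y_j=\{h_j^L\ge L/\kappa\}$. By (2.2) there is $\eta=e^{-cL/A_w}$ such that $w\{\nu_R\ge L/2\kappa\}\lesssim\eta\,w(R)$ for every $R\in\mathcal D$. We claim that
$$w\Big(R\cap\bigcup_{j\le j(R)}Y_j\Big)\lesssim\eta\,w(R),\qquad\sum_{j\le j(R)}w(R\cap Y_j)\lesssim\eta A_w\,w(R).\tag{4.1}$$
The first estimate is immediate.

For the second, let $y\in R\cap Y_j$. At least $L/2\kappa$ of the cubes $P$ counted by $h_j^L(y)$ satisfy $\nu_P(y)\ge L/2\kappa$. Each $P$ is counted for at most $L$ values of $j$. Hence
$$\sum_{j\le j(R)}1_{R\cap Y_j}\le2\kappa\sum_{P\in\mathcal S,\,P\subset R}1_{\{\nu_P\ge L/2\kappa\}},$$
and (2.1) completes the proof of (4.1).

We shall repeatedly use the elementary inequality
$$\Big(\sum_ja_j\Big)^q\le q\sum_ja_j\Big(\sum_{i\le j}a_i\Big)^{q-1}\qquad(a_j\ge0,\ q>1).\tag{4.2}$$

For $R\in\mathcal D$ and an integer $\ell\ge1$, let $\Psi_R^\ell(y)$ be the sum of $\langle\sigma\rangle_Q$ over the dyadic $Q\subseteq R$ such that
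$$y\in3Q\cap Y_{j(Q)},\qquad\text{and either }\ j(Q)>j(R)-\ell\ \text{ or }\ h^\ell_{j(Q)}(y)\ge1 .$$

**Lemma 4.3.** *We have*
$$\int(\Psi_R^\ell)^{p-1}dw\lesssim\eta\,\ell^{p-1}A|R|,\qquad\int(\Psi_R^\ell)^pdw\lesssim\eta\,\ell^pAA_\sigma\,\sigma(R).$$
*If every $Y_j$ is replaced by $\mathbb R^d$, the same estimates hold with $\eta=1$.*

*Proof.* Let $\mathcal A$ consist of $R$ and of those subcubes of $R$ that are neighbours of a cube in $\mathcal S$. This family is Carleson. Let $\mathcal V$ be given by Lemma 2.1 with $u_1=u_2=\sigma$.

Fix $y$ and $V\in\mathcal V$. We show that only $O(\ell)$ cubes $Q$ with $\pi_{\mathcal V}Q=V$ contribute to $\Psi_R^\ell(y)$. At each scale at most $3^d$ cubes satisfy $y\in3Q$, so the cubes with $j(Q)>j(R)-\ell$ number $O(\ell)$.

For the other cubes $Q$, note that no $P\in\mathcal S$ containing $y$ has $j(Q)\le j(P)<j(V)$. Otherwise the ancestor of $Q$ at scale $j(P)$ would belong to $\mathcal A$ and be smaller than $V$. Let $i$ be the largest scale below $j(V)$ of a cube of $\mathcal S$ containing $y$. Then $h_{j(Q)}^\ell(y)\ge1$ forces $i<j(Q)\le i+\ell$, as required.

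It follows that $\Psi_R^\ell\lesssim\ell\,\Phi_R$, where
$$\Phi_{U}=\sum_{V\in\mathcal V,\,V\subseteq U}\langle\sigma\rangle_V1_{Z_V},\qquad Z_V=3V\cap\bigcup_{j\le j(V)}Y_j .$$
By (4.1), $w(Z_V)\lesssim\eta\,w(3V)$.

We claim that for $0<q\le p-1$ and $\gamma=q/(p-1)$ there is $\lambda=\lambda(q)$ such that
$$\int\Phi_{U}^q\,dw\lesssim\eta A^\gamma\langle w\rangle_{\lambda U}^{1-\gamma}|U|\qquad(U\in\mathcal D).\tag{4.3}$$
We use the bound $\langle\sigma\rangle_V\lesssim_\lambda(A/\langle w\rangle_{\lambda V})^{1/(p-1)}$.

If $q\le1$, subadditivity bounds the integral by $C\eta A^\gamma\sum_{V\subseteq U}\langle w\rangle_{3V}^{1-\gamma}|V|$, and (2.3) gives (4.3).

For any $q>1$, (4.2) gives
$$\int\Phi_U^q\,dw\lesssim\sum_{V\subseteq U}\langle\sigma\rangle_V\sum_{U'\in\mathcal D_{j(V)},\ U'\subset5V}\int\Phi_{U'}^{q-1}dw .\tag{4.4}$$
Suppose that $q\le p-1$ and that (4.3) holds for $q-1$ with dilation factor $\lambda$. Then the right side of (4.4) is $\lesssim\eta A^\gamma\sum_{V\subseteq U}\langle w\rangle_{(\lambda+4)V}^{1-\gamma}|V|$. So (4.3) follows by (2.3) and induction.

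The case $q=p-1$ of (4.3) gives the first assertion. Inserting it into (4.4) with $q=p$ gives $\int\Phi_R^p\,dw\lesssim\eta A\sum_V\sigma(V)$. The second assertion follows from (2.1). The version without the sets $Y_j$ has the same proof with $Z_V=3V$. ∎

### 4.3. Proof of Proposition 4.1

Apply Lemma 4.2 to $k_j=2^{-jd}1_{\Gamma_j^L}$, with $f=F\sigma$ and $g=Gw$.

**One scale.** For $Q\in\mathcal D_j$, Hölder's inequality and (4.1) give
$$\frac1{|Q|}\int_QF\,d\sigma\int_{3Q\cap Y_j}G\,dw\lesssim(\eta A)^{1/p}\|F1_Q\|_{L^p(\sigma)}\|G1_{3Q}\|_{L^{p'}(w)}.$$
Summing over $Q$ yields $\mathfrak a\lesssim(\eta A)^{1/p}$.

**Direct testing.** Fix $R$. Split $\int_Rk_j(x,y)\,d\sigma(x)=u_j(y)+v_j(y)$, where $u_j$ comes from the set $\{h_j^L(x)\le m\}$ and $v_j$ from $\{h_j^L(x)>m\}$. All sums below are over $j\le j(R)$.

If $u_j(y)\ne0$, then $y\in Y_j$ and $\tau_j(y)\le\kappa m$. Thus $\sum_ju_j\le\Psi_R^{\kappa m}$, and Lemma 4.3 gives
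$$\int\Big(\sum_ju_j\Big)^pdw\lesssim\eta L^{p/2}AA_\sigma\,\sigma(R).\tag{4.5}$$

For the second part, (4.2) and the definition of $\Gamma_j^L$ give
$$\int\Big(\sum_jv_j\Big)^pdw\le p\sum_j\sum_{Q\in\mathcal D_j,\,Q\subseteq R}\frac1{|Q|}\int_{Q\cap\{h_j^L>m\}}J_Q\big(\kappa h_j^L(x)\big)\,d\sigma(x),\tag{4.6}$$
where
$$J_Q(k)=\int_{3Q\cap\{\tau_j\le k\}}\Big(\sum_{i\le j}v_i\Big)^{p-1}dw .$$

Let $y\in3Q$ satisfy $\tau_j(y)\le k$. Among the cubes of $\mathcal S$ that contain $y$ and have scale less than $j$, let $P$ be the $m$-th largest. Then $j(P)\ge j-k$. We also have
$$v_i\le\sum_{Q'\in\mathcal D_i}\langle\sigma\rangle_{Q'}1_{3Q'\cap Y_i},\qquad h_i^L\ge1\ \text{ on }Y_i.$$
Separating the scales $i>j(P)$ from the scales $i\le j(P)$ gives
$$\sum_{i\le j}v_i(y)\le\sum_{U\in\mathcal D_j,\ U\subset5Q}\Psi_U^k(y)+\sum_{P'\text{ a neighbour of }P}\Psi_{P'}^L(y).$$
The cubes $P$ that arise in this way are disjoint. By (2.2) for Lebesgue measure, their total measure is $\lesssim e^{-cm}|Q|$. Lemma 4.3 therefore yields
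$$J_Q(k)\lesssim\eta A\big(k^{p-1}+L^{p-1}e^{-c\sqrt L}\big)|Q|\lesssim\eta Ak^{p-1}|Q|.$$

For $m<h\le L$ we have $h^{p-1}\le h\max(m^{p-2},L^{p-2})$. Also $\sum_jh_j^L\le L\nu_R$ on $R$. By (2.1), the right side of (4.6) is thus
$$\lesssim\eta A\max(m^{p-2},L^{p-2})\,LA_\sigma\,\sigma(R)=\eta AA_\sigma\max(L^{p/2},L^{p-1})\,\sigma(R).$$
Together with (4.5), this gives $\mathfrak T\lesssim(\eta AA_\sigma)^{1/p}L^{\max(1/2,1/p')}$.

**Dual testing.** The function to be tested is at most
$$u^*=\sum_{Q\subseteq R}\frac{w(Q\cap Y_{j(Q)})}{|Q|}\,1_{3Q\cap\{h^L_{j(Q)}\ge1\}}.$$
Let $\widetilde\Psi$ be defined like $\Psi$, with $w$ in place of $\sigma$ and $\mathbb R^d$ in place of $Y_j$. Apply (4.2), and then Lemma 4.3 to the weight $\sigma\in A_{p'}$, whose characteristic is $A^{p'-1}$. This gives
$$\begin{aligned}\int(u^*)^{p'}d\sigma&\lesssim\sum_{Q\subseteq R}\frac{w(Q\cap Y_{j(Q)})}{|Q|}\sum_{U\in\mathcal D_{j(Q)},\,U\subset5Q}\int(\widetilde\Psi_U^L)^{p'-1}d\sigma\\&\lesssim(LA)^{p'-1}\sum_{j\le j(R)}w(R\cap Y_j).\end{aligned}$$
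By (4.1), $\mathfrak T^*\lesssim(LA)^{1/p}(\eta A_w)^{1/p'}$. The proposition follows. ∎

### 4.4. Conclusion

For $\alpha>0$ we have $\sum_{L\in\mathbb L}L^\alpha e^{-cL/A_w}\lesssim A_w^\alpha$. We sum Proposition 4.1 over $L$, and do the same with $(\sigma,p')$ in place of $(w,p)$. Note that $[\sigma]_{A_{p'}}^{1/p'}=A^{1/p}$.

The first sum in Theorem 1 satisfies the known estimate
$$\sum_{S\in\mathcal S}\langle|f|\rangle_{3S}\langle|g|\rangle_{3S}|S|\lesssim A^{1/p}\big(A_w^{1/p'}+A_\sigma^{1/p}\big)\|f\|_{L^p(w)}\|g\|_{L^{p'}(\sigma)}.$$
This is the bound for sparse operators from [HL], combined with the three lattice theorem of [LN].

Dyadic step functions are dense in $L^p(w;E)$, and the $E^*$-valued ones are norming. Hence
$$\|T\|_{L^p(w;E)}\lesssim A^{1/p}\Big(A_w+A_\sigma+A_w^{\max(\frac12,\frac1{p'})}A_\sigma^{1/p}+A_\sigma^{\max(\frac12,\frac1p)}A_w^{1/p'}\Big).$$
For $p=2$ this is the mixed estimate of Theorem 2.

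In general, $A_w\lesssim A$ and $A_\sigma\lesssim A^{1/(p-1)}$ by [HP]. For $p\ge2$ the bracket is therefore $O(A)$, because $\frac1{2(p-1)}\le\frac1p$. By symmetry it is $O(A^{1/(p-1)})$ for $p\le2$. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

Let $E$ be UMD and $\|\Omega\|_\infty\le1$. Constants may now depend on $E$. We use the following standard facts; see [HNVW, P].

1. The Fourier projections onto half-spaces are uniformly bounded on $L^2(\mathbb R^d;E)$.
2. The space $L^2(\mathbb R^d;E)$ is UMD, and hence has an equivalent uniformly convex norm. The dual $E^*$ is also UMD.
3. Mikhlin's theorem holds: if $|\xi|^{|\alpha|}|\partial^\alpha\mu(\xi)|\le1$ for $|\alpha|\le d$, then $\mu$ is a Fourier multiplier on $L^2(\mathbb R^d;E)$ of norm $O(1)$.

Multiplier norms are invariant under linear changes of variables. So fact 3 has the following consequence.

**(M)** If $G$ is a Schwartz function with $G(0)=0$, $B$ is an invertible matrix and $J\subset\mathbb Z$ is finite, then the multiplier norm of $\sum_{j\in J}G(2^jB\xi)$ is bounded by a Schwartz seminorm of $G$, uniformly in $B$ and $J$.

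### 5.1. A substitute for orthogonality

Divide the faces of $[-1,1]^d$ into $(d-1)$-dimensional cubes of side $1/n$. Call their radial projections to the sphere *$n$-caps*.

Seeger's argument [S] sums the contributions of such caps by Plancherel's theorem. We replace this by the uniform convexity argument of Gurariĭ–Gurariĭ and James for basic sequences; see [J].

**Lemma 5.1.** *There is $\gamma=\gamma(d,E)\in(0,1)$ with the following property. Suppose that for each $n$-cap $\omega$, the function $u_\omega\in L^2(\mathbb R^d)\otimes E$ has Fourier support in $\bigcup_{\theta\in\bar\omega}\{|\theta\cdot\xi|\le4|\xi|/n\}$. Then*
$$\Big\|\sum_\omega u_\omega\Big\|_2\lesssim n^{d-1-\gamma}\max_\omega\|u_\omega\|_2 .$$

*Proof.* We may assume that $n$ is large, and by symmetry we treat only the face $x_1=1$. Its caps are indexed by $\nu=(\nu_2,\dots,\nu_d)\in\{-n,\dots,n-1\}^{d-1}$. On the Fourier support of $u_\nu$,
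$$|n\xi_1+\nu_2\xi_2+\dots+\nu_d\xi_d|\lesssim|\xi|.$$
In particular $|\xi|\lesssim\max_{i\ge2}|\xi_i|$ there.

Split frequency space into $2(d-1)$ cones, according to which of $\pm\xi_2,\dots,\pm\xi_d$ is largest. The projections onto these cones are bounded by fact 1. By symmetry, consider the cone where $\xi_2$ is largest, and let $v_\nu$ be the projection of $u_\nu$.

Fix $\nu_3,\dots,\nu_d$. On the Fourier support of $v_\nu$,
$$\Big|\nu_2+\frac{n\xi_1+\nu_3\xi_3+\dots+\nu_d\xi_d}{\xi_2}\Big|\le C_1$$
for an integer $C_1=C_1(d)$. Restrict $\nu_2$ to one residue class modulo $2C_1+1$, and order the $v_\nu$ by $\nu_2$.

Let $x$ and $y$ be the sums over two consecutive blocks of this sequence. Some half-space projection $\Pi$ satisfies $\Pi x=x$ and $\Pi y=0$. In the uniformly convex norm, therefore, $\max(\|x\|,\|y\|)\le C\|x-y\|$. Uniform convexity gives
$$\|x+y\|\le2^{1-\gamma}\max(\|x\|,\|y\|)$$
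for a fixed $\gamma\in(0,1)$. By induction, a block of $2^k$ terms has norm at most $2^{k(1-\gamma)}\max\|v_\nu\|$. Pad the sequence with zeros to a dyadic length. Then sum over the residue classes and the $O(n^{d-2})$ choices of $\nu_3,\dots,\nu_d$. ∎

Choose $\phi\in C_c^\infty(\mathbb R)$ supported in $[1/4,1]$ with $\sum_j\phi(2^{-j}r)=1$ for $r>0$. Put
$$K_j(z)=\Omega(z/|z|)|z|^{-d}\phi(2^{-j}|z|),\qquad T^Jf=\sum_{j\in J}K_j*f$$
for finite $J\subset\mathbb Z$. Condition (H1) holds up to a constant. Fix an even $\varrho\in C_c^\infty((-2,2))$ with $\varrho=1$ on $[-1,1]$.

### 5.2. The $L^2$ bound

**Lemma 5.2.** *The operators $T^J$ are uniformly bounded on $L^2(\mathbb R^d;E)$.*

*Proof.* We use the frequency decomposition of [DR]. We have $\widehat{K_0}(\xi)=\int\Omega(\theta)\psi(\theta\cdot\xi)\,d\theta$, where $\psi$ is the Fourier transform of $\phi(r)/r$. Put $\beta(\xi)=\varrho(|\xi|)-\varrho(2|\xi|)$. The multiplier of $T^J$ is
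$$\sum_{j\in J}\widehat{K_0}(2^j\xi)\varrho(2^j|\xi|)+\sum_{k\ge1}\int\Omega(\theta)\,\mu^\psi_{k,\theta}(\xi)\,d\theta,$$
where
$$\mu^a_{k,\theta}(\xi)=\sum_{j\in J}a(2^j\theta\cdot\xi)\beta(2^{j-k}\xi).$$
The first sum is covered by (M), since $\widehat{K_0}(0)=0$.

In coordinates with $\theta=e_1$, apply (M) with $B\xi=(\xi_1,2^{-k}\xi')$ and $G(\zeta)=a(\zeta_1)\beta(2^{-k}\zeta_1,\zeta')$. It shows that the multiplier norm of $\mu^a_{k,\theta}$ is bounded by a Schwartz seminorm of $a$, uniformly in $k$ and $\theta$.

Let $n=\lfloor2^{k/2}\rfloor$ and $\psi_n=\psi\,\varrho(\cdot/n)$. The part $a=\psi-\psi_n$ contributes $O(1/n)$. For $a=\psi_n$, the integral over an $n$-cap is a multiplier of norm $O(n^{1-d})$. Its support is as in Lemma 5.1, because $2^j|\theta\cdot\xi|\le2n$ and $2^j|\xi|\ge n^2/2$ on the support of each term. Thus the $k$-th integral has multiplier norm $O(n^{-\gamma})$, which is summable in $k$. ∎

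The function in (H2) is supported in $3R$. So Lemma 5.2 and the Cauchy–Schwarz inequality give (H2), up to a constant.

### 5.3. The cancellation estimate

**Lemma 5.3.** *Let $P$ range over disjoint dyadic cubes with $\Sigma=\sum|P|<\infty$. Let $b_P$ be supported in $P$, with $\int b_P=0$ and $\|b_P\|_1\le|P|$. For each $s\ge1$ we can write*
$$\sum_PK_{j(P)+s}*b_P=e_1+e_2,\qquad\|e_1\|_1\lesssim2^{-s/3}\Sigma,\qquad\|e_2\|_2\lesssim2^{-\gamma s/3}\Sigma^{1/2}.$$

*Proof.* Errors of approximation in $L^1$ can be absorbed into $e_1$. So we may assume that there are finitely many $P$ and that the $b_P$ are simple functions. Write $j=j(P)+s$ and $n=\lfloor2^{s/3}\rfloor$.

For a Schwartz function $a$ on $\mathbb R$ and an $n$-cap $\omega$, define a kernel by
$$K^a_{j,\omega}*f(x)=\int_\omega\Omega(\theta)\int_{\mathbb R}r^{d-1}a(r)f(x-2^jr\theta)\,dr\,d\theta .$$
It is supported in the double cone over $\omega$, and is bounded by $2^{-jd}\sum_\pm|a(\pm2^{-j}|z|)|$. With $\chi(r)=\phi(r)r^{-d}$, we have $K_j=\sum_\omega K_{j,\omega}^\chi$.

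Define $\chi_n$ and $\varphi_j$ by
$$\widehat{\chi_n}=\widehat\chi\,\varrho(\cdot/n),\qquad\widehat{\varphi_j}(\xi)=\varrho(2^j|\xi|/n^2).$$
Put
$$u_\omega=\sum_PK^{\chi_n}_{j,\omega}*(b_P-\varphi_j*b_P),\qquad e_2=\sum_\omega u_\omega .$$
Every Schwartz seminorm of $\chi-\chi_n$ is $O(1/n)$. By cancellation, $\|\varphi_j*b_P\|_1\lesssim n^22^{-s}|P|\le|P|/n$. Hence the remainder $e_1$ satisfies $\|e_1\|_1\lesssim\Sigma/n$.

On the Fourier support of each term of $u_\omega$, we have $2^j|\xi|\ge n^2$, and $2^j|\theta\cdot\xi|\le2n$ for some $\theta\in\bar\omega$. So Lemma 5.1 applies, and it remains to show that $\|u_\omega\|_2\lesssim n^{1-d}\Sigma^{1/2}$.

Pick $\theta\in\omega$ and set
$$\|z\|_\omega=|z\cdot\theta|+n|z-(z\cdot\theta)\theta|,\qquad W_j(z)=2^{-jd}(1+2^{-j}\|z\|_\omega)^{-d-1}.$$
On the double cone we have $\|z\|_\omega\lesssim|z|$, so $|K^{\chi_n}_{j,\omega}|\lesssim W_j$. Moreover,
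$$W_j(z-z')\le W_j(z)(1+2n2^{-j}|z'|)^{d+1}.$$
This implies $W_j*|\varphi_j|\lesssim W_j$ and $W_j*|b_P|\lesssim W_j*1_P$. Therefore $|u_\omega|\lesssim\sum_PW_{j(P)+s}*1_P$.

After a linear change of variables, the maximal theorem gives $\|\sup_iW_i*h\|_2\lesssim n^{1-d}\|h\|_2$ for $h\ge0$. Hence
$$\int|u_\omega|\,h\lesssim\int_{\bigcup P}\sup_iW_i*h\lesssim n^{1-d}\Sigma^{1/2}\|h\|_2 .\qquad∎$$

In the setting of (H3), the sum is supported in $3R$ and $\Sigma\le|R|$. So Lemma 5.3 gives (H3), up to a constant. The adjoint condition is the same statement for $\Omega(-\cdot)$ and $E^*$.

Thus a fixed multiple of $T^J$ is $\delta$-admissible, with $\delta=\delta(d,E)>0$. For $f\in C_c^\infty\otimes E$ and $J=[-k,k]\cap\mathbb Z$, we have $T^Jf\to T_\Omega f$ pointwise as $k\to\infty$. Theorem 2, Fatou's lemma and density give the weighted estimates.

For the weak type bound, take the Calderón–Zygmund decomposition $f=g+\sum b_P$ at height $1$. Lemma 5.2 handles $g$. Outside $\bigcup3P$, only the terms $K_{j(P)+s}*b_P$ with $s\ge1$ contribute to $T^J\sum b_P$. By Lemma 5.3, their sum is a function of $L^1$ norm $O(\|f\|_1)$ plus a function of $L^2$ norm $O(\|f\|_1^{1/2})$. Chebyshev's inequality gives $|\{|T^Jf|>1\}|\lesssim\|f\|_1$, and we pass to the limit as before. This proves Theorem 3. ∎

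## 6. Proof of Theorem 4

The idea is to concentrate $w$ and $\sigma$ near two interlaced lattices. The directions from one lattice to the other form a very small set, on which we can take $\Omega=1$.

### 6.1. The kernel

For an integer $N$ put $n=3^N$ and $\lambda=n^{-3}$. Let $\Theta_N$ be the set of unit vectors within distance $C_2\lambda$ of some $z/|z|$ with $z\in\mathbb Z^d$ and $0<|z|_\infty\le4n$. Here $C_2$ is a large dimensional constant. Then
$$|\Theta_N|\lesssim n^d\lambda^{d-1}\le3^{-N}.$$
Choose $N_0$ so that $\Theta=\bigcup_{N\ge N_0}\Theta_N$ covers at most half of the sphere. Set
$$\Omega=1_\Theta-\frac{|\Theta|}{|\Theta^c|}1_{\Theta^c}.$$
This function is even, has mean zero, and satisfies $\|\Omega\|_\infty=1$.

Since $T_\Omega$ is self-adjoint, $\|T_\Omega\|_{L^p(w)}=\|T_\Omega\|_{L^{p'}(\sigma)}$. As $[\sigma]_{A_{p'}}=[w]_{A_p}^{1/(p-1)}$, the assertions of the theorem for $p$ and for $p'$ are equivalent. So assume $p\ge2$.

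For large $N\ge N_0$, let $H=N^{p-1}\ge N$. It suffices to find a weight with
$$[w]_{A_p}\lesssim H,\qquad\|T_\Omega\|_{L^{p'}(\sigma)}\gtrsim HN^{1/p}=H^{1+\frac1{p(p-1)}}.\tag{6.1}$$

### 6.2. The weight

Let $I=[-\frac12,\frac12)^d$, $x_0=(\frac14,0,\dots,0)$ and $\rho=N^{-1/d}/16$. Put
$$v(x)=\max\big\{1,(|x-x_0|/\rho)^{-d+1/N}\big\}.$$
The standard estimate for power weights gives $[v]_{A_1}\lesssim N$. For large $N$ we have $\lambda\le\rho$, and $\lambda^{1/N}=3^{-3}$. Direct integration gives
$$\int_Iv\lesssim1,\qquad\int_{B(x_0,\lambda)}v\gtrsim1.\tag{6.2}$$

Define $\mathbb Z^d$-periodic weights by the following formulas on $I$:
$$w_0(x)=(2|x|_\infty)^{-d+1/H},\qquad w_k(x)=\begin{cases}(2|x|_\infty)^{-d}\,v(x)^{1-p},&x\in I\setminus\lambda I,\\\lambda^{-d}\,w_{k-1}(nx/\lambda),&x\in\lambda I.\end{cases}$$
Since $n$ is odd, $\lambda I$ consists of $n^d$ full periods of the rescaled weight. We call them *subcells*.

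Let $r=\lceil H/N\rceil+1$, $w=w_r$ and $\sigma_k=w_k^{1-p'}$. We have $\int_Iw_0=dH$, $\sigma_0\le1$, and
$$\int_Iw_k\le d\log(1/\lambda)+\int_Iw_{k-1},\qquad\int_I\sigma_k\le\int_Iv+\lambda^d\int_I\sigma_{k-1}.$$
Hence, uniformly for $0\le k\le r$,
$$\int_Iw_k\lesssim H,\qquad\int_I\sigma_k\lesssim1,\qquad w_k\approx1\ \text{ on }\{x\in I:|x|_\infty\ge3/8\}.\tag{6.3}$$

The periodic power weight $w_0$ satisfies $[w_0]_{A_p}\le[w_0]_{A_1}\lesssim H$. We show that
$$[w_k]_{A_p}\le\max\{CH,[w_{k-1}]_{A_p}\}\qquad(1\le k\le r),$$
which proves the first half of (6.1). Let $Q$ be a cube of side $\ell$, and consider the quantity $\langle w_k\rangle_Q\langle\sigma_k\rangle_Q^{p-1}$.

If $\ell\ge1/16$, it is $O(H)$ by (6.3) and periodicity.

If $\ell<1/16$ and $Q$ misses $\mathbb Z^d+[-\frac18,\frac18]^d$, then $w_k$ is comparable on $Q$ to a translate of $v^{1-p}$. That weight has $A_p$ characteristic at most $[v]_{A_1}^{p-1}\lesssim H$.

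Otherwise we may assume that $Q\subset[-\frac3{16},\frac3{16}]^d$, where $v=1$. Outside $\lambda I$, the weight $w_k$ agrees on $Q$ with $u=\max(\lambda,2|x|_\infty)^{-d}$. This function satisfies $\langle u\rangle_Q\lesssim N\inf_Qu$. There are four cases.

- If $Q\cap\lambda I=\emptyset$, the quantity is $O(N)$.
- If $Q\subset\lambda I$, it is at most $[w_{k-1}]_{A_p}$.
- If $Q$ meets both $\lambda I$ and its complement and $\ell\le\lambda/(8n)$, then $w_k\approx\lambda^{-d}$ on $Q$ by (6.3).
- If $Q$ meets both and $\ell>\lambda/(8n)$, put $t=\max(\ell,\lambda)$. Then $\inf_Qu\approx t^{-d}$, and the subcells meeting $Q$ have total measure $\lesssim\min(\ell,\lambda)^d$. By (6.3), $\langle w_k\rangle_Q\lesssim Ht^{-d}$ and $\langle\sigma_k\rangle_Q\lesssim t^{d/(p-1)}$.

This proves $[w]_{A_p}\lesssim H$.

### 6.3. The lower bound

Call $I$ the *cell of level $r$*. If $J$ is a cell of level $k\ge1$, divide its concentric *core* $\lambda J$ into $n^d$ equal cubes. These are the cells of level $k-1$ in $J$, and we call them *siblings*.

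Put $\mu_k=\lambda^{-d(r-k)}$. The cells of level $k$ have total measure $1/\mu_k$. On each of them, $w$ is $\mu_k$ times a rescaled copy of $w_k$.

Let $Z$ be the union of the cells of level $0$. For every cell $J$ of level $k$,
$$w(Z\cap J)=dH\mu_k|J|.\tag{6.4}$$
In particular, $f=w1_Z$ satisfies $\|f\|_{L^{p'}(\sigma)}^{p'}=w(Z)=dH$.

Let $J$ be a cell of level $k$ with $1\le k\le r-1$, with centre $c_J$ and side $\ell_J$. Let $B_J$ be the ball with centre $c_J+\ell_Jx_0$ and radius $\lambda\ell_J$. These balls lie in $J\setminus\lambda J$. They are pairwise disjoint and have positive distance from $Z$. By (6.2),
$$\sigma(B_J)\gtrsim\mu_k^{1-p'}|J|.\tag{6.5}$$

Let $x\in B_J$ and $y\in Z$. There are two possibilities.

- The point $y$ lies in $J$ or in a sibling of $J$. It then lies in the core of that cell, so $(x-y)/\ell_J=z+x_0+O(\lambda)$ with $z\in\mathbb Z^d$ and $|z|_\infty<n$.
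- The points $x$ and $y$ lie in the cores of two distinct siblings of a higher level. If their side is $\ell$, then $(x-y)/\ell=z+O(\lambda)$ with $z\in\mathbb Z^d$ and $0<|z|_\infty<n$.

In both cases the direction of $x-y$ belongs to $\Theta_N$, where $\Omega=1$. Summing (6.4) over the siblings of $J$ gives
$$T_\Omega f(x)=\int_Z\frac{w(y)}{|x-y|^d}\,dy\gtrsim H\mu_k\log n\gtrsim HN\mu_k\qquad(x\in B_J).$$
By (6.5),
$$\|T_\Omega f\|_{L^{p'}(\sigma)}^{p'}\gtrsim\sum_{k=1}^{r-1}(HN\mu_k)^{p'}\mu_k^{1-p'}\mu_k^{-1}\ge\frac HN(HN)^{p'}.$$
Dividing by $\|f\|_{L^{p'}(\sigma)}^{p'}=dH$ and taking $p'$-th roots gives $\|T_\Omega\|_{L^{p'}(\sigma)}\gtrsim HN^{1/p}$. This completes the proof of (6.1) and of Theorem 4. ∎
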